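\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fM}{\mathfrak{M}}
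\newcommand{\II}{\mathrm{II}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\adj}{\mathrm{adj}}

\title{Cubic fivefolds with defect and nine Hassett divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a cubic fivefold with isolated singularities has positive defect. Cones aside, this happens exactly when its smooth hyperplane sections are all special cubic fourfolds of discriminant $8$, $12$, $14$, $18$, $20$, $24$, $30$, $32$ or $48$. Conversely, every smooth cubic fourfold of one of these discriminants is such a section. We bound the discriminant by restricting Borcherds products to a pencil of hyperplane sections, and we construct the nine families from the Segre cubic fivefold. As an application, a symplectic compactification of the $42$-dimensional intermediate Jacobian fibration of a cubic fourfold is unique if and only if the fourfold avoids these nine Hassett divisors.
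\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\bP^{2k}$ be a complex hypersurface with isolated singularities. Its Betti numbers satisfy Poincar\'e duality, with one possible exception recorded by the \textbf{defect}
$$\sigma(X):=b_{2k}(X)-b_{2k-2}(X)=b_{2k}(X)-1.$$
For a cubic threefold the defect is the rank of the group of Weil divisors modulo Cartier divisors. Marquand and Viktorova proved that it is positive exactly when the threefold contains a plane or a rational normal cubic scroll \cite[Theorem 1.5]{MV}. In terms of the Hassett divisors $\calC_d$ \cite{Has00}, a smooth cubic fourfold can therefore have a hyperplane section with defect only if it lies in $\calC_8\cup\calC_{12}$. Their motivation was the intermediate Jacobian fibration of the hyperplane sections \cite{LSV}, in which defect produces reducible fibers.

A smooth cubic fourfold $Y$ has a second intermediate Jacobian fibration, found by Iliev and Manivel \cite{IM08}. It is formed by the cubic \emph{fivefolds} that have $Y$ as a hyperplane section. Liu, Liu and Xu compactified it to an irreducible symplectic variety of dimension $42$ and of a new deformation type \cite{LLX}. In this paper we solve the defect problem for this fibration. The answer is governed by the set
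$$\calN:=\{8,\ 12,\ 14,\ 18,\ 20,\ 24,\ 30,\ 32,\ 48\}.$$

\begin{theorem}\label{thm:main}
Let $X\subset\bP^6$ be a cubic fivefold with isolated singularities which is not a cone. The following are equivalent:
\begin{enumerate}
\item $\sigma(X)>0$;
\item there is a $d\in\calN$ such that every smooth hyperplane section of $X$ lies in $\calC_d$.
\end{enumerate}
\end{theorem}

There is no assumption on the type of the singularities. The second result shows that the list cannot be shortened. Note that a cubic with a smooth hyperplane section has isolated singularities.

\begin{theorem}\label{thm:fourfold}
A smooth cubic fourfold is a hyperplane section of a cubic fivefold which has positive defect and is not a cone if and only if it lies in $\calC_d$ for some $d\in\calN$.
\end{theorem}

\begin{remark}
The nonempty Hassett divisors have $d=8,12,14,18,20,24,26,30,32,36,38,42,44,48,\dots$. Thus $26$ is missing from $\calN$, while $48$ occurs after a gap. The value $26$ satisfies our main inequality and is excluded by a congruence modulo $8$. The value $48$ comes from a relation among the vanishing cycles of $22$ nodes, with fifteen coefficients $\pm1$, six coefficients $\pm2$ and one coefficient $\pm3$.
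\end{remark}

The cubic fivefolds extending $Y$, other than cones, are parametrised by the weighted projective space $B=\bP(1^{15},2^6,3)$. Let $J_U\to U\subset B$ be the family of intermediate Jacobians over the open set of smooth fivefolds with trivial stabiliser. A \textbf{symplectic compactification} is a projective $\bQ$-factorial terminal symplectic variety $\calJ$ with a Lagrangian fibration $\pi:\calJ\to B$ and an identification $\pi^{-1}(U)=J_U$. These come from the minimal model program \cite{LLX,Sac}, which does not say whether the outcome depends on choices.

\begin{theorem}\label{thm:fibration}
Let $Y$ be a smooth cubic fourfold and let $\calJ\to B$ be a symplectic compactification of $J_U$. The following are equivalent:
\begin{enumerate}
\item $Y\notin\calC_d$ for all $d\in\calN$;
\item $\calJ$ is the only symplectic compactification of $J_U$;
\item translation by any rational section is a regular automorphism of $\calJ$.
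\end{enumerate}
\end{theorem}

In dimension five the defect comes from cycles of codimension two, and we study it through Hodge theory. A class responsible for the defect makes a pencil of hyperplane sections into a rational curve in the closure of some $\calC_d$, on which the Hodge bundle has degree one. For a suitable class this curve is free. Topology then forces a general deformation of it to have at least $52$ singular members with nontrivial monodromy. On the other hand, each embedding of the lattice of $\calC_d$ in the even unimodular lattice of signature $(26,2)$ gives a modular form, and hence an upper bound for that number.

\begin{remark}
Several ingredients come from earlier work. The modular forms are the quasi-pullbacks of \cite{BKPS}. They were applied to Kodaira dimensions in \cite{GHS07}, and to those of the $\calC_d$ in \cite{TVA}. Ma \cite{Ma} related their weights to Mukai models of K3 surfaces, and Li and Zhang \cite{LZ} counted special members of pencils of cubic fourfolds by modular forms. Our freeness statement is an analogue of Beauville's theorem on K3 surfaces in Fano threefolds \cite{Bea04}. The link between defect and linear systems through the nodes is classical (see \cite{Dim90}), and the matroid of the Segre cubic threefold was used by Gwena \cite{Gwe05}. Projection from a node relates a cubic fivefold to a Fano threefold of genus $4$. Numerical Sarkisov links for non-factorial Fano threefolds are tabulated in \cite{Kal12}, but we do not use them. For uniqueness of compactifications of $OG10$ type, see \cite{MO22}.
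\end{remark}

\subsection*{Outline}
Background is collected in \S\ref{sec:prelim}. In \S\ref{sec:pencils} we bound the discriminant when the general hyperplane section through each singular point has an $ADE$ singularity. The other singularities are treated in \S\ref{sec:wild}, which proves Theorem \ref{thm:main}. In \S\ref{sec:segre} we construct the nine families and prove Theorem \ref{thm:fourfold}. Theorem \ref{thm:fibration} is proved in \S\ref{sec:IJ}.

\section{Preliminaries}\label{sec:prelim}
In \S\ref{subsec:periods} we recall the period map of cubic fourfolds. We describe the defect by monodromy in \S\ref{subsec:monodromy}, and attach local invariants to nodes in \S\ref{subsec:nodes}. The Borcherds form is recalled in \S\ref{subsec:borcherds}. Cohomology has rational coefficients unless stated otherwise, $h$ is the hyperplane class, and a \textbf{root} is a lattice vector of square $2$.

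\subsection{Periods of cubic fourfolds}\label{subsec:periods}
For a smooth cubic fourfold $Y$, the lattice $\Lambda=H^4(Y,\bZ)_{\mathrm{prim}}$ is even of signature $(20,2)$, with the discriminant form of $A_2$. Orthogonal projection identifies $H^4(Y,\bZ)/\bZ h^2$ with $\Lambda^\vee$. The \textbf{discriminant} of a primitive vector $\zeta\in\Lambda^\vee$ is $d=3\zeta^2$. We have $d\equiv0 \bmod 6$ if $\zeta\in\Lambda$, and $d\equiv2\bmod 6$ otherwise. The locus $\calC_d$ consists of the smooth cubics with a primitive Hodge class $\zeta\in\Lambda^\vee$ of discriminant $d$. It is a closed irreducible divisor if $d\geq8$ and $d\equiv0,2\bmod6$, and is empty otherwise. Cubics containing a plane lie in $\calC_8$, and cubics containing a cubic scroll lie in $\calC_{12}$ \cite{Has00}.

Let $\bD\subset\bP(\Lambda_\bC)$ be the period domain and $\lambda$ its tautological line bundle. Put $\Lambda_\zeta=\Lambda\cap\zeta^\perp$ and $\bD_\zeta=\bD\cap\zeta^\perp$. Let $\fM$ be the moduli stack of cubic fourfolds with at worst $ADE$ singularities. It is a smooth Deligne--Mumford stack. The vanishing cycles of $Y_0\in\fM$ form a finite root system $R\subset\Lambda$, with Weyl group $W$, which is orthogonal to the limit period $\omega_0\in\bD$.

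\begin{theorem}[{\cite{Voi86}, \cite[Theorem 3.1]{Loo09}, \cite{Laz10}}]\label{thm:period}
Let $Y_0=V(F)\in\fM$.
\begin{enumerate}
\item The period map identifies the Kuranishi space of $Y_0$ with the germ of $\bD/W$ at $\omega_0$. The singular cubics correspond to the mirrors $r^\perp$, $r\in R$.
\item No vector of $\Lambda^\vee$ of square $2/3$ is orthogonal to $\omega_0$.
\item The pullback of $\lambda$ to $\fM$ is generated at $Y_0$ by the Griffiths residue of $\Omega/F^2$.
\end{enumerate}
\end{theorem}

The references phrase (1) for coarse spaces. The form above follows by purity of the branch locus, since the map to $\bD/W$ is quasi-finite and is \'etale at smooth and one-nodal cubics.

\subsection{Defect and monodromy}\label{subsec:monodromy}
Let $Y=V(F)\subset\bP^5$ be smooth. A cubic fivefold $X$ with $X\cap\{x_6=0\}=Y$ has an equation
\begin{equation}\label{eq:ext}
F+x_6Q+x_6^2\,l+c\,x_6^3,
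\end{equation}
where $Q,l,c$ are forms of degrees $2,1,0$ in $x_0,\dots,x_5$. Fix a complement to the span of the partial derivatives of $F$ in the space of quadrics. A unique substitution $x_i\mapsto x_i+a_ix_6$ puts $Q$ in this complement. After it, $X$ is a cone if and only if $(Q,l,c)=0$. Dividing by the rescaling of $x_6$ gives the space $B=\bP(1^{15},2^6,3)$.

Let $D(X)\subset\Lambda_\bQ$ be the subspace invariant under the monodromy of the smooth hyperplane sections of $X$.

\begin{lemma}\label{lem:D}
Let $X$ be a cubic fivefold with isolated singularities which is not a cone.
\begin{enumerate}
\item Restriction to $Y$ identifies $H_6(X)=H^4(X_\reg)$ with $\bQ h^2\oplus D(X)$. Hence $\sigma(X)=\dim D(X)$. Moreover $D(X)$ is the space of invariants of any pencil with smooth base locus.
\item $D(X)$ consists of Hodge classes.
\item For a very general hyperplane section, every Hodge class in $\Lambda_\bQ$ lies in $D(X)$.
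\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $H_6(X)\to H_4(Y)$ is injective, because $X\setminus Y$ is affine of dimension $5$. Its image is invariant. Conversely, take a pencil with smooth base locus $Z$. By the global invariant cycle theorem its invariants come from a resolution of $\mathrm{Bl}_ZX$. As $H^2(Z)=\bQ h$, they come from $H^4(X_\reg)$.

(2) The space $D(X)$ is a sub-Hodge structure. If it contains $H^{3,1}$, then the period is constant, and by local Torelli all nearby sections are isomorphic to $Y$. The section $x_6=t\ell$ has equation $F+t\ell Q+t^2\ell^2l+t^3c\ell^3$. So for every linear form $\ell$, the first nonzero coefficient of a positive power of $t$ lies in the Jacobian ideal of $F$. The Jacobian ring is Gorenstein with socle in degree $6$. This gives $Q=0$, then $l=0$, then $c=0$, a contradiction.

(3) The Radon transform is an equivalence on perverse sheaves modulo constant ones \cite{Bry86}. Applied to the simple object $IC_X$, it shows that the semisimple local system $\Lambda_\bQ$ has at most one nontrivial irreducible summand. The Hodge classes of a very general section form a proper subrepresentation containing $D(X)$, so they coincide with $D(X)$.
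\end{proof}

\subsection{Local invariants at nodes}\label{subsec:nodes}
Let $p\in X$ be a node, and let $Q_p$ be the exceptional quadric fourfold of the blow up of $p$. Let $\alpha,\beta$ be the classes of the two families of planes in $Q_p$. The fourth cohomology of the link of $p$ is $H^4(Q_p)/(\alpha+\beta)=\bQ\alpha$. For $\zeta\in D(X)\subset H^4(X_\reg)$ we write $a_p(\zeta)\alpha$ for the restriction of $\zeta$ to the link.

If a member of a pencil passes through $p$ and has a node there, with vanishing cycle $r_p$, then
$$a_p(\zeta)=\pm(\zeta,r_p).$$
Indeed both sides depend only on the restriction to the link, and in the model $\sum_{i=1}^3x_iy_i=0$ the vanishing sphere meets $\{x_1=x_2=x_3=0\}$ transversally in one point. In particular $a_p(\zeta)\in\bZ$ if $\zeta\in\Lambda^\vee$.

\begin{lemma}\label{lem:squares}
If $X$ has only nodes and $\zeta\in D(X)$, then $3\zeta^2=\sum_pa_p(\zeta)^2$.
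\end{lemma}

\begin{proof}
Blow up the nodes to obtain $j:\widetilde X\to\widetilde\bP^6$, a smooth divisor of class $3h-2\sum E_p$. The class $\zeta$ extends to $\tilde\zeta\in H^4(\widetilde X)$. After adding multiples of the $E_p^2$ we have $\tilde\zeta|_{Q_p}=\frac12a_p(\zeta)(\alpha-\beta)$, which has square $\frac12a_p(\zeta)^2$. Now $j_*\tilde\zeta$ is orthogonal to $h^3$ and to all $E_p^3$, so it is zero. Therefore
$$0=\tilde\zeta\cdot j^*j_*\tilde\zeta=\tilde\zeta^2\cdot\Big(3h-2\sum E_p\Big)=3\zeta^2-\sum a_p(\zeta)^2.\qedhere$$
\end{proof}

\subsection{The Borcherds form}\label{subsec:borcherds}
We use the quasi-pullback of Borcherds' form $\Phi_{12}$ in the following form.

\begin{theorem}[\cite{Bor95}, \cite{BKPS}; see also \cite{GHS07}]\label{thm:borcherds}
Let $\zeta^2>0$, and embed $\Lambda_\zeta$ in an even unimodular lattice $\II'$ of signature $(26,2)$. Let $\rho$ be the number of roots of $\II'$ orthogonal to $\Lambda_\zeta$. There is a holomorphic section $\Psi$ of $\lambda^{12+\rho/2}$ on $\bD_\zeta$ which changes sign under the reflection in any root of $\Lambda_\zeta$. Its zero set is the union of the hyperplanes $r^\perp$, where $r$ runs over the roots of $\II'$ not orthogonal to $\Lambda_\zeta$.
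\end{theorem}

\section{Pencils of hyperplane sections}\label{sec:pencils}
In this section and the next, $X$ is a cubic fivefold with isolated singularities which is not a cone.

\begin{definition}
A singular point $q\in X$ is \textbf{mild} if a general hyperplane section through $q$ has an $ADE$ singularity at $q$.
\end{definition}

\begin{theorem}\label{thm:mild}
If all singular points of $X$ are mild, then $D(X)$ is spanned by primitive vectors of $\Lambda^\vee$ whose discriminants lie in $\calN$.
\end{theorem}

In \S\ref{subsec:free} we choose a spanning set and reduce to defect one. In \S\ref{subsec:count} we count the singular members of a pencil in two ways, and in \S\ref{subsec:neighbours} we choose the lattices that make the two counts incompatible.

\subsection{Extremal classes and free curves}\label{subsec:free}
Assume that the singularities of $X$ are mild, and fix a general pencil $\{Y_t\}$ of hyperplane sections. Its base locus is smooth and all its members lie in $\fM$. It is a family $\calX$ of cubics in the $\bP^5$-bundle
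$$P=\mathrm{Bl}_{\bP^4}\bP^6=\bP(\calO^{\oplus5}\oplus\calO(-1))\longrightarrow\bP^1.$$
If $E$ is the exceptional divisor, then $K_{P/\bP^1}+2\calX=h-E$ is the class of a fiber. By Theorem \ref{thm:period}(3),
\begin{equation}\label{eq:degree}
\deg\lambda=1.
\end{equation}

Let $R_t\subset\Lambda$ be the root system of vanishing cycles of $Y_t$. When $X$ is smoothed, each singular member splits into nodal ones with vanishing cycles in $R_t$. By Lefschetz theory the $R_t$ therefore span $\Lambda_\bQ$. The functional that a root defines on $D(X)$ does not depend on the path used to transport it.

\begin{definition}
A primitive vector $\zeta\in\Lambda^\vee\cap D(X)$ is \textbf{extremal} if the only elements of $D(X)$ orthogonal to all the sets $R_t\cap\zeta^\perp$ are the multiples of $\zeta$.
\end{definition}

Choose roots in $\bigcup R_t$ that give a basis of $D(X)^\vee$. The dual basis consists of multiples of extremal vectors, so extremal vectors span $D(X)$. \emph{For the rest of this section we fix an extremal $\zeta$, of discriminant $d$.} We must show that $d\in\calN$.

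Consider the stack of smooth cubics together with a primitive Hodge class $\xi\in\Lambda^\vee$ of discriminant $d$. Let $\fM_d\to\fM$ be the normalisation of $\fM$ in this stack. By Theorem \ref{thm:period}(1), $\fM_d$ has local charts $\bD_\xi/W_\xi$, where $W_\xi\subset W$ is the stabiliser of $\xi$. This stabiliser is generated by the reflections in $R\cap\xi^\perp$, so $\fM_d$ is smooth by Chevalley's theorem. The pencil and the invariant class $\zeta$ define a morphism $\varphi:\bP^1\to\fM_d$.

\begin{lemma}\label{lem:free}
The bundle $\varphi^*T_{\fM_d}$ is globally generated.
\end{lemma}

\begin{proof}
By \eqref{eq:degree} it suffices to show that every section $s$ of $\varphi^*\Omega^1_{\fM_d}\otimes\lambda^{-1}$ is zero. We have $\Omega^1_{\bD_\zeta}\otimes\lambda^{-1}=\lambda^\perp/\lambda$, with the orthogonal taken in $\Lambda_\zeta\otimes\bC$. So over the smooth members $s$ is a holomorphic section of the middle Hodge bundle of $\Lambda_\zeta$.

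Near a singular member $Y_t$, the map $\varphi$ lifts to $\bD_\zeta$ on a finite cover of a disc. On that cover $s$ is a holomorphic combination of differentials of $W_\zeta$-invariant functions. Hence $s$ extends holomorphically over the centre, and its value there is $W_\zeta$-invariant. In particular the Hodge norm of $s$ is bounded.

Let $\omega$ be a local generator of $\lambda$. The form $(s,\nabla\omega)$ is single-valued and is holomorphic on the covers above, so it is holomorphic. It defines a global section of $\Omega^1_{\bP^1}\otimes\lambda^{-1}$, which must vanish. Thus the Higgs field kills $s$. By Griffiths' curvature formula, $\|s\|^2$ is then subharmonic, and it is constant only if the $(2,2)$-class representing $s$ is flat (see \cite[\S7]{Sch73}). A bounded subharmonic function on a punctured sphere is constant. So $s$ is a flat invariant class, that is,
$$s\in(D(X)\cap\zeta^\perp)\otimes\bC.$$
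Its invariance under each $W_\zeta$ says that it is orthogonal to every $R_t\cap\zeta^\perp$. As $\zeta$ is extremal, $s=0$.
\end{proof}

\begin{proposition}\label{prop:deform}
There is a cubic fivefold $X'$ near $X$, with a pencil of hyperplane sections whose base locus is smooth and whose members lie in $\fM$, such that:
\begin{enumerate}
\item $D(X')=\bQ\zeta$, and some smooth member has no nonzero Hodge class in $\Lambda_\zeta$;
\item each local monodromy is trivial or is the reflection in a root of $\Lambda_\zeta$;
\item if $d\equiv2\bmod6$, then $X'$ has only nodes. The member through a node has a single node and trivial monodromy, and $n+2\delta=96$. Here $\delta$ is the number of nodes of $X'$ and $n$ is the number of reflections in (2).
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:free} the deformations of $\varphi$ are unobstructed, and the evaluation map to $\fM_d$ is smooth. Let $\varphi'$ be a very general small deformation. Then $\varphi'$ passes through a very general point of $\fM_d$, and it meets the divisor of singular cubics transversally at general points of its components (cf.\ \cite[II.3]{Kol96}). The bundle $P\to\bP^1$ is rigid. So the family given by $\varphi'$ is again a divisor of class $3h$ in $P$, that is, a pencil on a cubic fivefold $X'$. This gives (1), by Lemma \ref{lem:D}.

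A component of the divisor of singular cubics is locally the image of $\bD_\zeta\cap r^\perp$ for a root $r$. At its general point $R\subset\bQ\zeta+\bQ r$. So $W_\zeta$ is trivial or is generated by one reflection, and transversality gives (2).

Now assume $\zeta\notin\Lambda$. If $R$ had rank two, then $\zeta$ would lie in its weight lattice. For $R=2A_1$ this gives $2\zeta\in\Lambda$, which is impossible as $|\Lambda^\vee/\Lambda|=3$. For $R=A_2$ it gives $A_2^\vee=A_2+\bZ\zeta\subset\Lambda^\vee$, contrary to Theorem \ref{thm:period}(2). Hence $R=\{\pm r\}$, and the member has one node, with smoothing parameter $(r,\omega)^2$. If $(r,\zeta)=0$, this parameter has a simple zero along $\varphi'$ and $X'$ is smooth at that point. Otherwise it has a double zero, the monodromy is trivial, and $X'$ has a node. The total number of zeros is the class $3\cdot2^5=96$ of a smooth cubic fivefold.
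\end{proof}

\subsection{Counting singular members}\label{subsec:count}
We keep $X'$ and its pencil, and let $n$ be the number of members with nontrivial local monodromy.

\begin{lemma}\label{lem:lower}
We have $n\geq52$.
\end{lemma}

\begin{proof}
Let $Z$ be the base locus, a smooth cubic threefold, and let $f:\mathrm{Bl}_ZX'\to\bP^1$ be the pencil. Its fibers are rational homology manifolds with $H^3=0$, so $R^3f_*\bQ=R^5f_*\bQ=0$. Hence
$$H^1(\bP^1,R^4f_*\bQ)=H^5(\mathrm{Bl}_ZX')=H^5(X')\oplus H^3(Z).$$
Let $j$ be the inclusion of the set of smooth members. The cup product on this group factors through $H^1(\bP^1,j_*j^*R^4f_*\bQ)=H^1(\bP^1,j_*\Lambda_{\zeta,\bQ})$, and it is nondegenerate on $H^3(Z)$. So $h^1(j_*\Lambda_{\zeta,\bQ})\geq10$.

The self-dual local system $\Lambda_{\zeta,\bQ}$ has rank $21$ and no invariants. Its Euler characteristic gives $h^1(j_*\Lambda_{\zeta,\bQ})=n-42$.
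\end{proof}

\begin{lemma}\label{lem:upper}
For every embedding $\Lambda_\zeta\subset\II'$ as in Theorem \ref{thm:borcherds}, $\Psi^2$ restricts to a nonzero section of $\calO_{\bP^1}(24+\rho)$ that vanishes at the $n$ points above. Consequently $\rho\geq28$.
\end{lemma}

\begin{proof}
The monodromy group is generated by reflections in roots of $\Lambda_\zeta$. So $\Psi^2$ is single-valued, and it is a holomorphic section of $\lambda^{24+\rho}$ on $\bP^1$. It is nonzero by Proposition \ref{prop:deform}(1), since the zeros of $\Psi$ are rational hyperplanes. At each of the $n$ points the period is orthogonal to a root of $\Lambda_\zeta$. By \eqref{eq:degree} and Lemma \ref{lem:lower} we get $52\leq n\leq24+\rho$.
\end{proof}

\subsection{Neighbouring lattices}\label{subsec:neighbours}
Glue $\Lambda$ and $E_6$ to an even unimodular lattice $\II$ of signature $(26,2)$. We apply Lemma \ref{lem:upper} to Kneser neighbours of $\II$. Let $\varpi_1,\dots,\varpi_6$ be the fundamental weights of $E_6$ in Bourbaki's numbering. The highest root $\theta$ pairs with them to $1,2,2,3,2,1$. Each row of the following table consists of an integer $m$ and a weight $\varpi$, and we put $d_0=6m^2-3\varpi^2$.

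$$
\begin{array}{c|c|c|c|c|c|c}
m&\varpi&\varpi^2&d_0&\{r\in E_6\text{ a root}: m\mid(r,\varpi)\}&\rho_0&\rho_1\\ \hline
3&\varpi_4&6&36&3A_2&18&24\\
3&\varpi_1+\varpi_2&16/3&38&A_4+A_1&22&26\\
3&\varpi_1+\varpi_6&4&42&D_4&24&26\\
3&\varpi_5&10/3&44&A_4+A_1&22&24\\
3&\varpi_3+\varpi_6&22/3&32&A_4+A_1&22&\\ \hline
4&\varpi_3+\varpi_5&12&60&A_3+2A_1&16&\\
4&\varpi_1+\varpi_2+\varpi_6&10&66&A_3+A_1&14&18\\
4&\varpi_1+\varpi_3&8&72&A_4&20&\\
4&\varpi_4&6&78&2A_2+A_1&14&\\ \hline
2&\varpi_5&10/3&14&A_5+A_1&32&
\end{array}
$$

In every row $(\theta,\varpi)\leq m$ and $\varpi^2<m^2$. The root system in the fifth column is obtained from the extended Dynkin diagram by deleting the nodes that occur in $\varpi$, and also the affine node if $(\theta,\varpi)<m$. It has $\rho_0$ roots. The last column, filled in where it is needed, is
$$\rho_1=\rho_0+2+2\,\#\{r\in E_6\text{ a root}:(r,\varpi)=m\}.$$

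\begin{lemma}\label{lem:neighbour}
Fix a row, and suppose that $d>24$, $d\geq d_0$ and $d\equiv d_0\bmod 6m$. There is an even unimodular lattice $\II'\subset\II_\bQ$ containing every $x\in\Lambda$ with $m\mid(x,\zeta)$, such that $\rho=\rho_0$ if $d>d_0$, and $\rho\leq\rho_1$ if $d=d_0$.
\end{lemma}

\begin{proof}
We have $\varpi\in E_6$ exactly when $3\mid d$, that is, when $\zeta\in\Lambda$. So after changing the sign of $\zeta$ if necessary, $\varpi+\zeta\in\II$. Its square is divisible by $2m$. Choose a simple root $r$ with $(r,\varpi)=1$, and an integer $i$ such that $v=\varpi+\zeta+imr$ has square divisible by $2m^2$. Then
$$\II'=\{x\in\II: m\mid(x,v)\}+\bZ\,\frac vm$$
is even and unimodular, and it contains the required elements of $\Lambda$.

A root of $\II'$ orthogonal to $\Lambda_\zeta$ has the form $(w+k\zeta)/m$ with $w\in E_6^\vee$. Here $k\in\bZ$, because $\zeta$ is primitive in $\Lambda^\vee$. We have $k^2d\leq6m^2\leq96$, so $|k|\leq1$. The roots with $k=0$ are those in the fifth column of the table.

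If $k=1$, then $w=\varpi-my$ with $y\in E_6$, and $w^2=2m^2-d/3\leq\varpi^2$, with equality only for $d=d_0$. If $y^2\geq4$, then $|w|\geq2m-|\varpi|>|\varpi|$, which is impossible. If $y$ is a root, then $w^2=\varpi^2+2m(m-(y,\varpi))\geq\varpi^2$. Hence $d=d_0$, and $y$ is either zero or a root with $(y,\varpi)=m$. The case $k=-1$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mild}]
Since $\zeta$ is a Hodge class on a smooth cubic, $d\geq8$ and $d\equiv0,2\bmod6$. We must exclude $d=26$, and all $d>32$ other than $48$.

Let $d>32$ and $d\neq48$. If $d\not\equiv12\bmod18$, use the row with $m=3$ and $d_0\equiv d\bmod18$. If $d\equiv12\bmod18$, then $d=66$ or $d\geq84$, and we use the row with $m=4$ and $d_0\equiv d\bmod24$. In each case Lemma \ref{lem:neighbour} gives $\rho\leq26$, contradicting Lemma \ref{lem:upper}.

Let $d=26$. Then $X'$ is nodal and $n=96-2\delta$, so $\delta\leq22$ by Lemma \ref{lem:lower}. Let $\delta_1$ be the number of nodes with $a_p(\zeta)$ odd. The last row of the table gives a section $\Psi^2$ of degree $56$. If $a_p(\zeta)$ is even, then $r_p\in\II'$, so $\Psi$ vanishes at the member through $p$. The local monodromy there is trivial, so $\Psi^2$ vanishes to order at least two. Therefore
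$$56\geq n+2(\delta-\delta_1)=96-2\delta_1,$$
and $20\leq\delta_1\leq\delta\leq22$. By Lemma \ref{lem:squares} we have $\sum a_p(\zeta)^2=26$. Reducing modulo $4$ gives $\delta_1=22$, so all $a_p(\zeta)$ are odd. Reducing modulo $8$ then gives $22\equiv26$, which is false.
\end{proof}

\section{Singularities that are not mild}\label{sec:wild}
We complete the proof of Theorem \ref{thm:main} by showing that the remaining singularities lead only to planes and cubic scrolls. As in \cite{MV}, the method is projection from a singular point.

\begin{proposition}\label{prop:wild}
Suppose that $X$ has a singular point $q$ that is not mild, and that $\sigma(X)>0$. Then a general hyperplane section of $X$ lies in $\calC_8\cup\calC_{12}$.
\end{proposition}

Put $q=[1:0:\dots:0]$ and write the equation of $X$ as $x_0Q(x_1,\dots,x_6)+G(x_1,\dots,x_6)$. Here $Q\neq0$, since $X$ is not a cone. A general hyperplane through $q$ lowers a positive corank by one. So if $\operatorname{rank}Q\geq4$, the section has a singularity of type $A$, and $q$ is mild. The next two lemmas treat the other ranks.

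\begin{lemma}
Proposition \ref{prop:wild} holds if $\operatorname{rank}Q\leq2$.
\end{lemma}

\begin{proof}
We may take $Q=x_1^2$ or $Q=x_1x_2$. For each $x_i$ dividing $Q$, the section $X\cap\{x_i=0\}$ is the cone with vertex $q$ over a cubic threefold $Z_i$. The singular locus of this section has dimension at most one, so $Z_i$ has isolated singularities.

Projection from $q$ identifies the complement of these cones with $\bA^5$ or $\bC^*\times\bA^4$. This has no Borel--Moore homology in degree $6$, so $H_6(X)$ comes from the union of the cones. The Hodge structure $H_6(X)$ is pure by Lemma \ref{lem:D}(1). Hence it is spanned by the homology of the individual cones, that is, by the groups $H_4(Z_i)$.

As $\sigma(X)>0$, some $Z_i$ has positive defect. By \cite[Theorem 1.5]{MV} it contains a plane or a cubic scroll. Every hyperplane section of $X$ that misses $q$ contains a linearly embedded copy of $Z_i$.
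\end{proof}

\begin{lemma}
Proposition \ref{prop:wild} holds if $\operatorname{rank}Q=3$.
\end{lemma}

\begin{proof}
Let $Q=Q(x_1,x_2,x_3)$, and let $G_0$ be the restriction of $G$ to $x_1=x_2=x_3=0$. If $G_0=0$, then $X$ contains a $\bP^3$ and its sections contain planes. If $G_0$ is not the cube of a linear form, then a general section through $q$ has a singularity of type $D$, and $q$ is mild. So we may assume that $G_0=x_4^3$.

\emph{Step 1: a normal form.} Give $x_0$ weight $0$, the entries of $u=(x_5,x_6)^T$ weight $1$, and $x_1,\dots,x_4$ weight $2$. The equation of $X$ splits by weight as $f_4+f_5+f_6$, where
$$f_4=x_0Q+\sum_{i=1}^3x_ib_i(u),$$
and $f_6$ is a cubic form in $x_1,\dots,x_4$. Work in the chart $x_0=1$, and let $x^*(u)$ be the critical point of $f_4$ with respect to $x_1,x_2,x_3$. Let $g_4(u)$ and $g_5(x_4,u)$ be the values of $f_4$ and $f_5$ at $x^*(u)$.

A general hyperplane through $q$ is given by $u=yu_0+\ell(x_1,\dots,x_4)u_1$, for constant vectors $u_0,u_1$. By the splitting lemma, the section is a sum of three squares and a function of $(x_4,y)$ with cubic term $x_4^3$. The part of weight $4$ of this function is $g_4(yu_0)$. If $g_4\neq0$, the singularity is $E_6$. If $g_4=0$, then all partial derivatives of $f_4$ vanish along $x^*(u)$. The part of weight $5$ is then $g_5(x_4,yu_0)$, a combination of $x_4y^3$ and $y^5$, and if it is nonzero the singularity is $E_7$ or $E_8$. As $q$ is not mild, $g_4=g_5=0$.

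The $b_i$ have no common zero on $\bP^1$, since one would give a line of singular points of $X$. The identity $g_4=0$ says that $(b_1,b_2,b_3)$ maps $\bP^1$ to the conic dual to $Q$. So the $b_i$ form a basis of the binary quadrics, and they determine $Q$ up to a scalar. After a linear change of coordinates,
$$f_4=\det M=x_0\det S-u^T\adj(S)u,\qquad S=\begin{pmatrix}x_1&x_2\\x_2&x_3\end{pmatrix},\quad M=\begin{pmatrix}S&u\\u^T&x_0\end{pmatrix}.$$
The critical point is $S=uu^T$. Thus $g_5=0$ says that $f_5$ vanishes where $M$ has rank one, so $f_5$ lies in the ideal of $2\times2$ minors of $M$. Comparing weights gives
$$f_5=\ell'(u)\det S-2e^T\adj(S)u,$$
where $\ell'$ is linear and $e$ is a vector of linear forms in $x_1,\dots,x_4$. Take $x_0+\ell'$ and $u+e$ as new coordinates. The equation of $X$ becomes
$$\det M+C(x_1,x_2,x_3,x_4)$$
for a cubic form $C$.

\emph{Step 2: a scroll.} We show that every smooth hyperplane section $Y$ of such a cubic lies in $\calC_{12}$. Since $\calC_{12}$ is closed, we may assume that $C$ is general. The curve $\{\det S=C=0\}\subset\bP^3$ is then a canonical curve of genus $4$ on a quadric cone. It has a tritangent plane that misses the vertex, and we may take this plane to be $x_4=0$.

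On the conic $S=(s,t)^T(s,t)$, the form $C|_{x_4=0}$ is the square of a binary cubic. Write this cubic as $sn_1+tn_2$, with $n_1,n_2$ linear in $x_1,x_2,x_3$. Then $C|_{x_4=0}$ differs from $(n_1,n_2)S(n_1,n_2)^T$ by a multiple of $\det S$, which we absorb into $x_0$. Let $N$ be the skew $3\times3$ matrix with axial vector $(n_1,n_2,0)$. Then $X\cap\{x_4=0\}$ has equation
$$\det M+(n_1,n_2)S(n_1,n_2)^T=\det(M+N).$$
So some hyperplane section of $Y$ is the determinant of a $3\times3$ matrix of linear forms. Perturb this matrix to a general one, and perturb the equation of $Y$ with it. The rank one locus of two rows is then a cubic scroll. Hence $Y$ is a limit of cubics in $\calC_{12}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\sigma(X)>0$, then by Theorem \ref{thm:mild} and Proposition \ref{prop:wild} a general hyperplane section lies in $\bigcup_{d\in\calN}\calC_d$. The family of smooth sections is irreducible and each $\calC_d$ is closed, so (2) holds. The converse follows from Lemma \ref{lem:D}(3).
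\end{proof}

\section{The Segre cubic fivefold}\label{sec:segre}
We now show that all nine discriminants occur. In \S\ref{subsec:relations} we produce classes in $D(X_0)$ for the Segre cubic
$$X_0=\Big\{\sum_{i=1}^8x_i=\sum_{i=1}^8x_i^3=0\Big\}\subset\bP^6.$$
In \S\ref{subsec:circuits} we find nine classes supported on minimal sets of nodes. In \S\ref{subsec:deform} we deform $X_0$ while keeping those nodes.

\subsection{Relations among the nodes}\label{subsec:relations}
The singularities of $X_0$ are $35$ nodes, namely the points with four coordinates $1$ and four coordinates $-1$. Let $\calR$ be the space of rational-valued functions $f$ on the nodes such that $\sum_pf(p)Q(p)=0$ for all quadrics $Q$.

Under the isomorphism between the alternating group $\mathfrak A_8$ and $\mathrm{GL}_4(\bF_2)$, the nodes correspond to the $35$ lines of $\bP^3(\bF_2)$. This permutation representation has irreducible constituents of dimensions $1$, $14$ and $20$ \cite{Atlas}. The restrictions of quadrics to the nodes are spanned by the functions $x_ix_j$. They form a quotient of the permutation representation on pairs, which is $1+7+20$. They include both constant and nonconstant functions, so they form $1+20$. Hence $\calR$ is the constituent of dimension $14$. Explicitly, it consists of the functions
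$$f_g(\ell)=\sum_{P\in\ell}g(P),\qquad\text{where } g:\bP^3(\bF_2)\to\bQ\text{ and }\sum_Pg(P)=0.$$

\begin{lemma}\label{lem:integral}
Let $f\in\calR$ have coprime integer values. For a suitable choice of the rulings $\alpha$, there is a primitive $\zeta\in\Lambda^\vee\cap D(X_0)$ with $a_p(\zeta)=f(p)$ for all $p$. Its discriminant is $\sum_pf(p)^2$.
\end{lemma}

\begin{proof}
A matching $\mu=\{i_1j_1,\dots,i_4j_4\}$ of $\{1,\dots,8\}$ gives a three-space $\Pi_\mu=\{x_{i_k}+x_{j_k}=0\text{ for all }k\}$ in $X_0$, and hence a class $\zeta_\mu\in\Lambda^\vee\cap D(X_0)$. Put
$$f_\mu=\operatorname{sgn}(i_1j_1\cdots i_4j_4)\prod_{k=1}^4\frac{x_{i_k}-x_{j_k}}2.$$
This function is $\pm1$ on the eight nodes in $\Pi_\mu$ and zero on the others. It lies in $\calR$, because $\sum_{\epsilon\in\{\pm1\}^4}\epsilon_1\epsilon_2\epsilon_3\epsilon_4Q(\epsilon)=0$ for any quadric $Q$.

The matchings with $p\in\Pi_\mu$ are the bijections from the positive to the negative coordinates of $p$. If two of them differ by a transposition, the three-spaces meet in a plane, so they give opposite rulings of $Q_p$. The sign of $f_\mu(p)$ changes as well. We can therefore choose the rulings so that $a_p(\zeta_\mu)=f_\mu(p)$ for all $p$ and $\mu$.

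For each of the $14$ noncrossing matchings $\mu$, let $A_\mu$ be the set of smaller elements of its pairs. These sets are distinct. Let $p_\mu$ be the node whose positive coordinates are indexed by $A_\mu$. If $f_\mu(p_{\mu'})\neq0$ and $\mu'\neq\mu$, then the elements of $A_{\mu'}$ have a larger sum than those of $A_\mu$. So the matrix $(f_\mu(p_{\mu'}))$ is triangular with diagonal entries $\pm1$, and $f$ is an integral combination of the $f_\mu$. The same combination of the $\zeta_\mu$ is the required class. It is primitive because the integers $a_p(\zeta)$ are coprime, and Lemma \ref{lem:squares} gives its discriminant.
\end{proof}

\subsection{Nine circuits}\label{subsec:circuits}
We call $0\neq f\in\calR$ a \textbf{circuit} if every element of $\calR$ that vanishes wherever $f$ does is a multiple of $f$.

\begin{proposition}\label{prop:circuits}
For each $d\in\calN$ there is a circuit $f$ with coprime integer values and $\sum_pf(p)^2=d$.
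\end{proposition}

\begin{proof}
We give functions $g$ with sum zero. In each case let $g'$ be a function with sum zero such that $f_{g'}$ vanishes on every line on which $f_g$ does. We check that $g'$ depends on only one parameter. The last column of each table lists the nonzero values of $|f_g|$, with multiplicities as exponents.

\emph{First construction.} Choose five points $e_1,\dots,e_5$ that span $\bF_2^4$ and have sum zero. The other ten points are $e_{ij}=e_i+e_j$. The lines are the ten secants $\{e_i,e_j,e_{ij}\}$, the fifteen tangents $\{e_i,e_{jk},e_{lm}\}$, and the ten lines $\{e_{ij},e_{jk},e_{ik}\}$. Let $g(e_{ij})=0$, and let $g(e_i)$ be as follows.
$$
\begin{array}{c|c|c}
d&g(e_1),\dots,g(e_5)&|f_g|\\ \hline
12&1,-1,0,0,0&1^{12}\\
24&1,1,-1,-1,0&1^{16}\,2^2\\
48&2,1,-1,-1,-1&1^{15}\,2^6\,3
\end{array}
$$
The incidence matrix of the last ten lines with the points $e_{ij}$ is the adjacency matrix of the Petersen graph, which is invertible. So $g'(e_{ij})=0$. The tangents give $g'(e_i)=0$ whenever $g(e_i)=0$. The secants give $g'(e_i)=-g'(e_j)$ whenever $g(e_i)=-g(e_j)$. Together with $\sum g'=0$, this leaves one parameter in each row.

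\emph{Second construction.} Fix a line $\ell_0$. The three planes through it divide the other points into quadruples $T_1,T_2,T_3$. There are $18$ \emph{chords}, each consisting of two points of one quadruple and a point of $\ell_0$. Complementary chords of a quadruple meet $\ell_0$ in the same point. The other $16$ lines are \emph{transversals}, with one point in each quadruple. Fix $P\in T_2$ and $P'\in T_3$, and let $6g$ take the following values.
$$
\begin{array}{c|rrrrrr|c}
d&\ell_0&T_1&P&T_2\setminus P&P'&T_3\setminus P'&|f_g|\\ \hline
8&2&-1&-1&-1&-4&2&1^8\\
14&2&-1&-7&-1&2&2&1^{14}\\
20&-4&2&-4&2&-4&2&1^{16}\,2\\
30&6&-3&3&-3&0&0&1^{21}\,3\\
32&-4&2&-10&2&2&2&1^{16}\,2^4\\
18&0&-3&-3&3&6&0&1^{18}
\end{array}
$$
In the first five rows $f_g$ vanishes on the chords of $T_1$ and of $T_2\setminus P$. The former force $g'$ to be a constant $s$ on $T_1$ and $-2s$ on $\ell_0$. The latter then force $g'=s$ on $T_2\setminus P$. The remaining values are determined by $s$ as follows.
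\begin{itemize}
\item $d=8$. The chords of $T_2$ give $g'(P)$, the transversals missing $P'$ give $g'$ on $T_3\setminus P'$, and the total sum gives $g'(P')$.
\item $d=14$. The transversals missing $P$ give $g'$ on $T_3$, and the total sum gives $g'(P)$.
\item $d=20$. The chords of $T_3\setminus P'$ give $g'$ on that set. The transversals through exactly one of $P,P'$ give the last two values.
\item $d=30$. The transversals through $P$ give $g'=-s-g'(P)$ on $T_3$. The total sum is then $-3s-3g'(P)$, so $g'(P)=-s$.
\item $d=32$. The chords of $T_3$ give $g'$ on $T_3$, and the total sum gives $g'(P)$.
\end{itemize}

For $d=18$, index the values of $g'$ on $T_1,T_2,T_3$ as $a_x,b_x,c_x$ with $x\in\bF_2^2$. Do this so that $P$ and $P'$ have index $0$ and the sums over transversals are $a_{x+y}+b_x+c_y$. These sums vanish when $x$ and $y$ are both nonzero. For distinct nonzero $x,y$ we get $b_x+c_x=b_y+c_y$ and $b_x+c_y=b_y+c_x$. So $g'$ is constant on $T_2\setminus P$ and on $T_3\setminus P'$, and hence on $T_1$. The chords of $T_3\setminus P'$ and the line $\ell_0$ now give $g'=0$ on $\ell_0$ and on $T_3\setminus P'$. The value on $T_1$ is therefore minus the value on $T_2\setminus P$. Finally, the chords through $P$ give $g'(P)$, and the transversal through $P$ and $P'$ gives $g'(P')$.
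\end{proof}

\subsection{Deforming the Segre cubic}\label{subsec:deform}

\begin{proof}[Proof of Theorem \ref{thm:fourfold}]
One direction follows from Theorem \ref{thm:main}. For the other, fix $d\in\calN$. Let $f$ be the circuit of Proposition \ref{prop:circuits}, let $\Sigma$ be its support, and let $\zeta$ be the class of Lemma \ref{lem:integral}. Since $f$ is a circuit, $h^1(\calI_\Sigma(2))=1$. The Hilbert function of $\Sigma$ increases strictly until it reaches $|\Sigma|$, so $h^1(\calI_\Sigma(3))=0$. Hence the cubic forms near $X_0$ that have a node near each point of $\Sigma$ form a complex manifold $V$, with tangent space $H^0(\calI_\Sigma(3))$ at $X_0$.

The class $\zeta$ restricts to zero on the link of each node outside $\Sigma$. So it extends to $H^4(X_\reg)$ for every $X\in V$. By Lemma \ref{lem:D}, all smooth hyperplane sections of such an $X$ lie in $\calC_d$.

Fix a hyperplane $H$ with $X_0\cap H$ smooth. The exact sequence
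$$H^0(\calI_\Sigma(3))\longrightarrow H^0(\calO_H(3))\longrightarrow H^1(\calI_\Sigma(2))\longrightarrow0$$
shows that the differential of the restriction map $V\to H^0(\calO_H(3))$ has corank one. So the fourfolds $X\cap H$ with $X\in V$ are Zariski dense in the irreducible divisor $\calC_d$.

As $F$ varies over the smooth cubic forms, the spaces $B$ of \S\ref{subsec:monodromy} form a proper family. In its total space, consider the locus of fivefolds all of whose smooth hyperplane sections lie in $\calC_d$. This locus is Zariski closed, so its image is closed. By the previous paragraph the image contains every cubic in $\calC_d$. The fivefolds in this locus are not cones, and they have positive defect by Lemma \ref{lem:D}(3).
\end{proof}

\section{Intermediate Jacobian fibrations}\label{sec:IJ}
Fix a smooth cubic fourfold $Y$, and let $X_b$ be the fivefold corresponding to $b\in B$. In \S\ref{subsec:local} we interpret the defect of $X_b$ as local cohomology on $B$. In \S\ref{subsec:unique} we deduce Theorem \ref{thm:fibration}.

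\subsection{Local cohomology on the base}\label{subsec:local}
Let $B_1\subset B$ be the set of points with trivial stabiliser for which $X_b$ is smooth or has a single node. Let $j:U\to B_1$ be the inclusion, and let $\bH$ be the local system $H^5(X_b,\bZ)$ on $U$.

\begin{lemma}\label{lem:base}
\begin{enumerate}
\item The complement of $B_1$ has codimension at least two.
\item The vanishing cycles are primitive, and $\bH_\bC$ is irreducible.
\item For a small neighbourhood $B'$ of $b\in B$ we have $H^1(B'\cap B_1,j_*\bH_\bQ)\cong H^6(X_b)/\bQ h^3=D(X_b)^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
A singular point of $X_b$ does not lie on $Y$, so it can be moved to $[0:\dots:0:1]$. The equation becomes $F+x_6Q$ with $Q$ arbitrary. Thus the discriminant is irreducible, and by Bertini's theorem its general member has a single node. The points with nontrivial stabiliser have codimension at least $16$. This proves (1).

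For general $Q$ and $l$ in \eqref{eq:ext}, the polynomial $F+Q+l$ is a Morsification of $F$. So the vanishing cycles generate $H_5(X_b\setminus Y,\bZ)$, which surjects onto $H_5(X_b,\bZ)$. They are conjugate up to sign, since the discriminant is irreducible. Now (2) follows from the Picard--Lefschetz formula.

For (3) we follow \cite[\S5]{BFNP}. Over an orbifold chart of $B$ the total space of the family \eqref{eq:ext} is smooth. By the decomposition theorem and the Lefschetz theorems, the direct image of $\bQ$ is a sum of shifted constant sheaves, the intersection complex of $\bH_\bQ$, and summands with smaller support in the middle perverse degree. A summand supported in codimension $c$ would make $H^{5+c}(X_b)$ jump at the general point of its support. This is impossible for $c\geq2$, because the singularities are isolated. It is impossible for $c=1$, because the vanishing cycles are nonzero. So $H^6(X_b)/\bQ h^3$ is the first local intersection cohomology group of $\bH_\bQ$. That group is unchanged by removing a subset of codimension two. The stabiliser of $b$ fixes $Y$ pointwise, so it acts trivially on $D(X_b)$, and we can pass from the chart to $B'$.
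\end{proof}

The family $J_U$ extends to a semiabelian scheme $J_1\to B_1$, with exponential sequence
$$0\longrightarrow j_*\bH\longrightarrow\operatorname{Lie}J_1\longrightarrow J_1\longrightarrow0.$$
Since the vanishing cycles are primitive, $J_1$ is the N\'eron model in codimension one. So every rational section $\nu$ is a section of $J_1$. It has a class $\partial_b\nu\in H^1(B'\cap B_1,j_*\bH_\bQ)$, called its singularity at $b$.

\begin{remark}
In \cite{LLX}, symplectic compactifications are obtained for general $Y$ by applying Sacc\`a's criterion \cite{Sac} to $J_1$. We do not revisit their existence. The argument below applies to any symplectic compactification, for any smooth $Y$.
\end{remark}

\subsection{Uniqueness of the compactification}\label{subsec:unique}

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
The morphism $\pi:\calJ\to B$ is equidimensional \cite[Theorem 1.7]{Sch20}. Over $B_1$, Mumford's compactification of $J_1$ is a smooth relative minimal model with irreducible fibers, so it is isomorphic to $\pi^{-1}(B_1)$ in codimension one. By Lemma \ref{lem:base}(1), $\calJ$ and $J_1$ agree in codimension one. In particular every vertical divisor of $\calJ$ is the pullback of a $\bQ$-divisor on $B$.

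Let $A$ be an ample divisor on $\calJ$. For a rational section $\nu$, let $t_\nu$ be the translation and put $L_\nu=t_\nu^*A-A$. By the theorem of the square, $L_\nu$ is additive in $\nu$ modulo pullbacks. The generic fiber has Picard number one by Lemma \ref{lem:base}(2). So $N^1(\calJ/B)_\bQ$ is spanned by $A$ and the $L_\nu$.

(1)$\Rightarrow$(2). By Theorem \ref{thm:fourfold}, $D(X_b)=0$ for all $b$. Fix $b$ and $\nu$. By Lemma \ref{lem:base}(3), some multiple $k\nu$ with $k>0$ is the exponential of a section of $\operatorname{Lie}J_1$ over $B'\cap B_1$. This section is a vertical vector field. It extends to the normal space $\pi^{-1}(B')$, and it is complete because $\pi$ is proper. Its flow at time one is $t_{k\nu}$. So $t_{k\nu}$ is regular over $B'$ and acts trivially on the cohomology of $\pi^{-1}(b)$. Hence $L_\nu$ is numerically trivial on $\pi^{-1}(b)$.

It follows that $N^1(\calJ/B)_\bQ=\bQ A$. The birational map from $\calJ$ to any other symplectic compactification is an isomorphism in codimension one. It pulls an ample divisor back to a relatively ample one, so it is an isomorphism.

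(2)$\Rightarrow$(3). Composing the identification $\pi^{-1}(U)=J_U$ with $t_\nu$ gives another symplectic compactification. By uniqueness $t_\nu$ is regular.

(3)$\Rightarrow$(1). Suppose that $Y\in\calC_d$ with $d\in\calN$. By Theorem \ref{thm:fourfold} there are a point $b\in B$ and a nonzero $\zeta\in\Lambda\cap D(X_b)$. After passing to a multiple, $\zeta$ is the class of an algebraic cycle on $Y$ \cite{Zuc77}. This cycle is homologically trivial on every smooth fivefold containing $Y$, so the Abel--Jacobi map gives a section $\nu$. Under Lemma \ref{lem:base}(3), $\partial_b\nu$ is the class of the cycle in $H^6(X_b)/\bQ h^3$ \cite{BFNP}. This class is the functional $(\zeta,\cdot)$ on $D(X_b)$, so $\partial_b\nu\neq0$.

If $t_\nu$ were regular, then $A+kL_\nu$ would be relatively ample for every $k\in\bZ$. So $L_\nu$ would be numerically trivial on $\pi^{-1}(b)$, and its class in $H^2(\pi^{-1}(b))=H^2(\pi^{-1}(B'))$ would vanish. But the Leray component of this class in $H^1(B'\cap U,\bH_\bQ)$ is a nonzero multiple of the image of $\partial_b\nu$. That image is nonzero, since $H^1(B'\cap B_1,j_*\bH_\bQ)$ injects into $H^1(B'\cap U,\bH_\bQ)$. So $t_\nu$ is not regular.
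\end{proof}

\end{document}
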